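\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\V{\mathcal{V}}
\def\SS{\mathcal{S}}
\def\div{\mathrm{div}}
\def\tr{\mathrm{tr}}
\def\Op{\mathrm{Op}}
\def\eps{\varepsilon}
\def\<{\langle}
\def\>{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title{\bf Stochastic parallel translations and\\ global regularity for the Navier--Stokes equations\\ with a generic energy preserving noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Navier--Stokes equations on $\T^3$ with an energy preserving transport noise acting on the velocity. Such a noise is known to prevent blow-up when it is placed on high Fourier modes, chosen according to the size of the data. We prove that the noise can be fixed in advance, and almost arbitrarily. For $N\geq2$ and an open dense set of $N$-tuples of smooth divergence free fields, the noise of intensity $A$ gives global smooth solutions for data of size $A^{\frac12-\frac3{2p}-\delta}$ in $L^p$, $p>3$, outside an event whose probability decays faster than any power of $A$. The main step is a subexponential $L^p$ bound for stochastic parallel translations.
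\end{abstract}

\section{Introduction}

Whether a random perturbation can prevent singularities in a fluid is a long-standing question. In \cite{FGP}, F.~Flandoli, M.~Gubinelli and E.~Priola showed that a noise of transport type restores uniqueness for linear transport equations. For a viscous incompressible fluid, such a noise leads to the equations
\begin{equation}\label{NS}
du+(u\cdot\nabla u+\nabla\pi-\Delta u)\,dt+\sqrt A\sum_{k=1}^N(\sigma_k\cdot\nabla u+\nabla\pi_k)\circ dW^k_t=f\,dt,\qquad \div\,u=0,
\end{equation}
see R.~Mikulevicius and B.~Rozovskii \cite{MR}. Here the $\sigma_k$ are divergence free vector fields on $\T^3$, and $A$ is the intensity of the noise. The energy balance is the same as for $A=0$.

In \cite{FL}, F.~Flandoli and D.~Luo used the scaling limit of L.~Galeati \cite{Galeati} to obtain global solutions, with high probability, when the noise acts on the vorticity. Equation \eqref{NS} is harder, because the quantity preserved by its noise is supercritical. A.~Agresti treated it first with hyperviscosity \cite{Agresti1}, and recently without \cite{Agresti2}. He proved that for every ball of $H^\gamma$, $\gamma>1/2$, or of certain subcritical Besov spaces, and for every $\eps>0$, there is a noise for which solutions starting in this ball are global with probability at least $1-\eps$. See \cite{ABL,JR,Zhao} for related models. In these works the noise is spread over many high frequencies, chosen in terms of the ball and of $\eps$, so that it acts as an eddy viscosity. They leave open whether one given noise regularizes \eqref{NS}, which noises do so, and how large the data may be for a given intensity.

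\vskip 2mm
For scalar equations, a fixed flow of large amplitude can enhance dissipation \cite{CKRZ} and suppress blow-up \cite{KX,IXZ}. Smooth random flows mix scalars exponentially fast \cite{DKK,BBP,GY,LTZ}. However, the transport of a scalar preserves all the $L^p$ norms. In \eqref{NS} the pressures $\pi_k$ destroy this property for $p\neq2$, and the direct estimate allows these norms to grow like $e^{CAt}$. The time needed for dissipation is of order $A^{-1}\log A$, so this estimate loses an uncontrolled power of $A$. For the deterministic transport of a divergence free vector, see A.~Kumar and F.~Weber \cite{KW}.

\vskip 2mm
The noise term in \eqref{NS} defines a stochastic parallel translation over the group of volume preserving diffeomorphisms, see A.~B.~Cruzeiro and P.~Malliavin \cite{CM}. Replacing divergence free fields by gradients gives the parallel translation in the Wasserstein space, studied by J.~Lott \cite{Lott} and by L.~Ambrosio and N.~Gigli \cite{AG}. In \cite{DFL}, H.~Ding, S.~Fang and X.-D.~Li observed that on the Wasserstein space over the circle, composing with the stochastic flow turns the equation of parallel translations into an SDE with bounded coefficients on a fixed Hilbert space. A.~Martin \cite{Martin} has since treated closed manifolds. We apply the idea of \cite{DFL} to divergence free fields, in $L^p$. The principal symbol of the resulting SDE is a product of rotations, and we show that such products have polynomially bounded norms as Fourier multipliers. It follows that stochastic parallel translations grow more slowly than any exponential in every $L^p$, $2\leq p<\infty$ (Theorem \ref{thLp}).

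\vskip 2mm
This allows us to answer the three questions above. Suppose that the flows of the $\sigma_k$, lifted to the unit cotangent bundle, have no common invariant probability measure. For $N\geq2$ this condition is open and dense, and it holds for
\[
\sigma_1=(1,2,3),\qquad \sigma_2=(\sin x_3,\sin x_1,\sin x_2)
\]
(Proposition \ref{propH}). Our main result, Theorem \ref{thmain}, says that for $p>3$, $\delta>0$ and large $A$, smooth mean zero data with
\[
\|u_0\|_p+\int_0^\infty\|f_t\|_p\,dt\leq A^{\frac12-\frac3{2p}-\delta}
\]
give a global smooth solution, with probability $1-O(A^{-R})$ for every $R$. Allowing a force is of some interest, since blow-up for the deterministic equations with a smooth force has recently been announced by OpenAI; see \cite{LeiRen}.

Several other ideas are borrowed. The reduction of high frequency growth to an equation for symbols is due to M.~Vishik \cite{Vishik} in the case of the linearized Euler equation, and we iterate it as in A.~Lasota and J.~Yorke \cite{LY}. Our condition on the noise is of the type introduced by H.~Furstenberg \cite{Furstenberg}. For scalars, expansion of covectors was turned into an essential spectral gap in \cite{BFP,DD}. Viscosity is represented by random translations as in \cite{CI}, and low modes are treated separately in the spirit of \cite{FP}.

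\section{Framework}

We equip $\T^3=\R^3/(2\pi\Z)^3$ with the normalized Lebesgue measure. The norms of $L^p$ and $W^{-1,p}$ are denoted by $\|\cdot\|_p$ and $\|\cdot\|_{-1,p}$. For a random field $v$ we put
\[
[v]_{p,q}=\bigl(\E\|v\|_p^q\bigr)^{1/q}.
\]
Let $\V$ be the space of smooth real divergence free fields of mean zero, and $H$ its closure in $L^2$. Let $\Pi=\nabla\Delta^{-1}\div$ be the orthogonal projection onto gradients, and $P=I-\Pi$. Let $\Gamma_\Lambda$ be the projection onto the Fourier modes $|\ell|\leq\Lambda$.

Fix smooth divergence free fields $\sigma_1,\dots,\sigma_N$ and a standard Brownian motion $W$ in $\R^N$, relative to a filtration $(\mathcal F_t)$. Let $D_k=\sigma_k\cdot\nabla$, and let $B_k=D\sigma_k$ be the Jacobian matrix. On all smooth vector fields, define
\begin{equation}\label{KJ}
K_k=\Pi B_k-B_k^T\Pi,\qquad L_k=D_k-K_k,\qquad J=\frac12\sum_k\bigl(K_k^2+[D_k,K_k]\bigr).
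\end{equation}
The operators $D_k,K_k,L_k$ are skew-symmetric. For $v\in\V$ we have $\Pi v=0$ and $\div(D_kv)=\div(B_kv)$. Hence
\begin{equation}\label{LP}
L_kv=P(\sigma_k\cdot\nabla v)\in\V .
\end{equation}
So the pressure only contributes the operator $K_k$, which has order zero. This replaces the explicit formula for the projection on the circle used in \cite{DFL}.

\vskip 2mm
Let $\SS=\T^3\times\mathbb S^2$. Functions on $\SS$ are identified with functions of $(x,\xi)$ homogeneous of degree zero in $\xi\neq0$. A diffeomorphism $\Phi$ and a vector field $\tau$ on $\T^3$ lift to $\SS$ by
\[
\hat\Phi(x,\xi)=\Bigl(\Phi(x),\frac{D\Phi(x)^{-T}\xi}{|D\Phi(x)^{-T}\xi|}\Bigr),\qquad
\hat\tau(x,\xi)=\bigl(\tau(x),\,-D\tau(x)^T\xi+\<D\tau(x)\xi,\xi\>\,\xi\bigr).
\]
A probability measure $\mu$ on $\SS$ is invariant under the flow of $\hat\tau$ if and only if $\int\hat\tau\varphi\,d\mu=0$ for every $\varphi\in C^\infty(\SS)$. The fields $\tau$ with this property form a Lie algebra.

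\begin{definition}\label{defH}
The family $(\sigma_1,\dots,\sigma_N)$ is non-degenerate if no probability measure on $\SS$ is invariant under the flows of all the $\hat\sigma_k$.
\end{definition}

A single flow always has an invariant measure, so $N\geq2$ is necessary.

\begin{proposition}\label{propH}
(i) The three shears $\tau_1=(0,\sin x_1,0)$, $\tau_2=(0,0,\sin x_2)$, $\tau_3=(\sin x_3,0,0)$ form a non-degenerate family. So does the pair $\sigma_1=(1,2,3)$, $\sigma_2=\tau_1+\tau_2+\tau_3$.

(ii) For every $N\geq2$, the non-degenerate families form an open dense subset of the space of $N$-tuples of smooth divergence free fields, with the $C^\infty$ topology.
\end{proposition}

\begin{proof}
Let $\mu$ be invariant under the three lifted shears. The flow of $\hat\tau_1$ fixes $x_1$ and sends $\xi$ to the direction of $\xi-t\xi_2\cos x_1\,e_1$. A point where $\xi_2\cos x_1\neq0$ is not recurrent, so $\xi_2\cos x_1=0$ on the support of $\mu$. By cyclic symmetry we may assume that the part $O$ of the support where $\xi_2\neq0$ is not empty. Each of the three flows keeps a point of $O$ in $O$ for small times, and $\cos x_1=0$ on $O$. Differentiating this identity along $\tau_3$ gives $\sin x_3=0$ on $O$. Differentiating the latter along $\tau_2$ gives $\sin x_2=0$. Differentiating once more along $\tau_1$ gives $\cos x_2\sin x_1=0$, a contradiction.

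For the pair, $\mathrm{ad}_{\sigma_1}^2$ multiplies $\tau_1,\tau_2,\tau_3$ by the distinct numbers $-1,-4,-9$. Hence the Lie algebra generated by $\sigma_1,\sigma_2$ contains the three shears. Item (ii) is proved in the Appendix.
\end{proof}

For a smooth matrix valued function $a$ on $\SS$, put
\[
\Op(a)g(x)=\sum_{\ell\in\Z^3\setminus\{0\}}e^{i\ell\cdot x}a(x,\ell)\,\hat g(\ell).
\]
This is a classical pseudo-differential operator of order zero, bounded on $W^{s,p}$ for $1<p<\infty$. We write $T\equiv T'$ if $T-T'$ is a pseudo-differential operator of order $-1$. Such an operator is compact on $L^2$ and bounded from $W^{-1,p}$ to $L^p$. For a diffeomorphism $\Phi$, put $T^\Phi g=\bigl(T(g\circ\Phi^{-1})\bigr)\circ\Phi$. We use the standard rules (see \cite[Section 18.1]{Hormander} and \cite{Taylor})
\begin{equation}\label{calc}
\begin{gathered}
\Op(a)\Op(b)\equiv\Op(ab),\qquad \Op(a)^*\equiv\Op(a^*),\\
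[\tau\cdot\nabla,\Op(a)]\equiv\Op(\hat\tau a),\qquad \Op(a)^\Phi\equiv\Op(a\circ\hat\Phi).
\end{gathered}
\end{equation}
For fixed $p$, the norms of these operators on $L^p$ and $W^{-1,p}$, and the norms of the remainders from $W^{-1,p}$ to $L^p$, stay bounded when $a,b,\tau,\Phi,\Phi^{-1}$ stay bounded in $C^m$, for a sufficiently large $m$. In particular
\begin{equation}\label{symb}
\begin{aligned}
K_k&\equiv\Op(\kappa_k),&\kappa_k(x,\xi)&=\xi\xi^TB_k(x)-B_k(x)^T\xi\xi^T\qquad(|\xi|=1),\\
J&\equiv\Op(\jmath),&\jmath&=\frac12\sum_k(\kappa_k^2+\hat\sigma_k\kappa_k).
\end{aligned}
\end{equation}
Note that $\kappa_k$ is a real antisymmetric matrix.

\section{Stochastic Navier--Stokes equations on $\T^3$}

We take $u_0\in\V$ and a deterministic force $f\in C([0,\infty);\V)$. Let $A\geq1$ and $\nu=1/A$. Replace $u(t)$, $W(t)$ by $\nu u(\nu t)$, $\nu^{-1/2}W(\nu t)$, and put $g_t=\nu^2f_{\nu t}$. By \eqref{LP}, Equation \eqref{NS} becomes
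\begin{equation}\label{NSnu}
du=\bigl(\nu\Delta u-P\div(u\otimes u)+g\bigr)\,dt-\sum_kL_ku\circ dW^k_t .
\end{equation}
The last term means $-\sum_kL_ku\,dW^k_t+\frac12\sum_kL_k^2u\,dt$.

Let $\theta:\R_+\to[0,1]$ be a Lipschitz function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $3<p<\infty$ and $M>0$, we consider the truncated equation
\begin{equation}\label{trunc}
du=\bigl(\nu\Delta u-\theta(\|u\|_p/M)\,P\div(u\otimes u)+g\bigr)\,dt-\sum_kL_ku\circ dW^k_t .
\end{equation}
For $0\leq\nu\leq1$ and $\Gamma=\Gamma_\Lambda$, $\Lambda\geq0$, we also consider the linear equation
\begin{equation}\label{lin}
dv=(\nu\Delta v-\Gamma v)\,dt-\sum_kL_kv\circ dW^k_t .
\end{equation}
When $\nu=\Lambda=0$, this is the equation of stochastic parallel translations. The next result is standard, and we only recall the estimates behind it.

\begin{proposition}\label{propWP}
For initial data in $\V$, Equation \eqref{trunc} with $\nu>0$ and Equation \eqref{lin} with $\nu\geq0$ have unique global adapted solutions with continuous paths in $\V$. Their norms in $C([0,T];H^m)$ have moments of all orders, for every $T$ and $m$.
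\end{proposition}

\begin{proof}
Let $Q=(1-\Delta)^m$, so that $\<w,w'\>_{H^m}=\<Qw,w'\>$. Since $Q$ and $D_k$ are scalar and $K_k$ has order zero, both $[Q,L_k]$ and $[[Q,L_k],L_k]$ have order $2m$. Therefore
\[
2\<L_kw,w\>_{H^m}=\<[Q,L_k]w,w\>,\qquad 2\<L_k^2w,w\>_{H^m}+2\|L_kw\|_{H^m}^2=\<[[Q,L_k],L_k]w,w\>
\]
are bounded by $C\|w\|_{H^m}^2$. For $m\geq2$, the nonlinear term in \eqref{trunc} is Lipschitz on bounded sets from $H^m$ to $H^{m-1}$. By the Gagliardo--Nirenberg inequalities,
\[
\|u\otimes u\|_{H^m}\leq C\|u\|_p\|u\|_{W^{m,2p/(p-2)}}\leq C\|u\|_p\|u\|_{H^m}^{1-3/p}\|u\|_{H^{m+1}}^{3/p}.
\]
Since $p>3$, the scalar product in $H^m$ of this nonlinear term with $u$ is at most $\frac\nu2\|\nabla u\|_{H^m}^2+C(M,\nu,m)\|u\|_{H^m}^2$. For $\nu>0$ the variational theory \cite{LiuRockner} thus applies in the triple $H^{m+1}\subset H^m\subset H^{m-1}$, after a further truncation in $H^m$. It\^o's formula gives moment bounds independent of this further truncation, which can then be removed.

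For \eqref{lin} these bounds are uniform in $\nu$. Moreover, the energy identity gives $\|v^\nu_t-v^{\nu'}_t\|_2\leq|\nu-\nu'|\int_0^t\|\Delta v_s^{\nu'}\|_2\,ds$. Letting $\nu\to0$ and interpolating yields the solution for $\nu=0$. Its uniqueness follows from the energy identity.
\end{proof}

Letting $M\to\infty$, we obtain the unique maximal smooth solution of \eqref{NSnu}. It coincides with the solution of \eqref{trunc} until its $L^p$ norm reaches $M$.

We denote by $S(t,s)\zeta$ the solution of \eqref{lin} equal to $\zeta$ at time $s$. Since the increments of $W$ after time $s$ are independent of $\mathcal F_s$, moment estimates for deterministic $\zeta$ extend, by conditioning, to $\mathcal F_s$-measurable $\zeta$. From now on, the constants $C$ may depend on the $\sigma_k$, on $\Lambda$ and on the exponents. They never depend on $\nu$, $M$, $t$ or the data.

\vskip 2mm
Let $p\geq2$, and let $z$ be a smooth random field with $dz=\alpha_0\,dt+\sum_k\alpha_k\,dW^k_t$. Applying It\^o's formula to $|z_t(x)|^p$ and integrating in $x$, we get
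\begin{equation}\label{ito0}
d\|z\|_p^p=\Bigl(p\int|z|^{p-2}\<z,\alpha_0\>\,dx+b_t\Bigr)dt+\sum_km^k_t\,dW^k_t,
\end{equation}
with $|b_t|\leq C\|z\|_p^{p-2}\sum_{k\geq1}\|\alpha_k\|_p^2$ and $|m^k_t|\leq p\|z\|_p^{p-1}\|\alpha_k\|_p$. Raising to the power $q/p\geq2$ gives
\begin{equation}\label{ito1}
\E\|z_t\|_p^q\leq\E\|z_0\|_p^q+C\int_0^t\E\Bigl(\|z_s\|_p^q+\sum_{k=0}^N\|\alpha_k(s)\|_p^q\Bigr)ds .
\end{equation}

Let $X_t$ be the stochastic flow of
\[
dX_t=\sum_k\sigma_k(X_t)\circ dW^k_t,\qquad X_0(x)=x .
\]
It consists of smooth volume preserving diffeomorphisms \cite{Kunita}.

\begin{proposition}\label{propIto}
Let $w$ be a continuous adapted process in $\V$ with $dw=h\,dt-\sum_kL_kw\circ dW^k_t$. Then
\begin{equation}\label{lagr}
d\bigl(w_t(X_t)\bigr)=\sum_k(K_kw_t)(X_t)\,dW^k_t+(Jw_t+h_t)(X_t)\,dt .
\end{equation}
Consequently, for $p\geq2$, the process $Y_t=\|w_t\|_p^p$ satisfies
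\begin{equation}\label{itoY}
dY_t=\Bigl(p\int|w|^{p-2}\<w,h\>\,dx+b_t\Bigr)dt+\sum_km^k_t\,dW^k_t,\qquad |b_t|+\sum_k|m^k_t|\leq CY_t .
\end{equation}
\end{proposition}

\begin{proof}
By the It\^o--Wentzell formula \cite[Section 3.3]{Kunita}, the coefficient of $dW^k$ is $(D_k-L_k)w=K_kw$, evaluated at $X_t$. The drift is $h+\frac12\sum_k(L_k^2+D_k^2-2D_kL_k)w$, and
\[
L_k^2+D_k^2-2D_kL_k=K_k^2+[D_k,K_k].
\]
This proves \eqref{lagr}. Since $X_t$ preserves the volume and $K_k,J$ are bounded on $L^p$, \eqref{itoY} follows from \eqref{ito0}.
\end{proof}

\section{Stochastic parallel translations in $L^p$}

No non-degeneracy is needed in this section. Let $2\leq p<\infty$, $q\geq2p$, and let $v$ solve \eqref{lin} with $\nu=0$ and $v_0\in\V$. Following \cite{DFL}, put $V_t=v_t(X_t)$. By \eqref{lagr},
\begin{equation}\label{SDE}
dV_t=\sum_kK_k^{X_t}V_t\,dW^k_t+(J-\Gamma)^{X_t}V_t\,dt .
\end{equation}
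The coefficients have the same norms on $L^p$ as $K_k$ and $J-\Gamma$. So \eqref{SDE} is a linear SDE on $L^p$ with bounded coefficients. The energy identity, \eqref{ito1} and Gronwall's lemma give
\begin{equation}\label{crude}
\|v_t\|_2\leq\|v_0\|_2,\qquad [v_t]_{p,q}\leq e^{Ct}\|v_0\|_p .
\end{equation}

To improve the second bound, we solve \eqref{SDE} at the level of symbols. For $z\in\SS$, define a matrix $a_t(z)$ by
\[
da_t(z)=\sum_k\kappa_k(\hat X_t(z))\,a_t(z)\circ dW^k_t,\qquad a_0(z)=I .
\]
The lift $\hat X_t$ is the stochastic flow of the fields $\hat\sigma_k$, so the It\^o form of this equation is
\begin{equation}\label{symbSDE}
da_t=\sum_k\kappa_k(\hat X_t)\,a_t\,dW^k_t+\jmath(\hat X_t)\,a_t\,dt .
\end{equation}
Since $\kappa_k$ is antisymmetric, $a_t(z)\in SO(3)$. The pair $(\hat X_t,a_t)$ solves an SDE with smooth coefficients on the compact manifold $\SS\times SO(3)$. By \cite[Chapter 4]{Kunita}, for every $m$ and $T$,
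\begin{equation}\label{moments}
\sup_{t\leq T}\bigl(\|X_t\|_{C^m}+\|X_t^{-1}\|_{C^m}+\|a_t\|_{C^m}\bigr)\quad\text{has moments of all orders.}
\end{equation}
These moments are bounded in terms of $m$, $T$, $N$ and finitely many derivatives of the $\sigma_k$.

The derivatives of $a_t$ in $\xi$ may grow exponentially in $t$, so Mikhlin's theorem does not help. The next lemma is the main point of the paper. Its bound does not depend on the matrices $G_j$.

\begin{lemma}\label{lemMult}
Let $b_1,\dots,b_n:\R^3\setminus\{0\}\to SO(3)$ be smooth and homogeneous of degree zero, and let $G_1,\dots,G_n$ be invertible real $3\times3$ matrices. Put
\[
b(\xi)=b_n(G_n\xi)\cdots b_1(G_1\xi),\qquad Z=1+\sum_{j=1}^n\|b_j\|_{C^3(\mathbb S^2)} .
\]
Then $\|\Op(b)\|_{L^p\to L^p}\leq C_p\,n^2Z^3$, where $C_p$ depends only on $p\in(1,\infty)$.
\end{lemma}

\begin{proof}
It is enough to bound $b$ as a Fourier multiplier on $L^p(\R^3)$. Indeed, if $b(0)$ is defined as the mean of $b$ on the sphere, de Leeuw's theorem \cite[Section 4.3]{Grafakos} transfers the bound to $\T^3$. Removing the zero mode changes the norm by at most a constant.

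The rows of the matrices $G_j$ are $3n$ linear forms. Their kernels cut $\mathbb S^2$ into convex spherical polygons, since those of $G_1$ already cut it into eight triangles. Each of these great circles is divided into at most $6n$ arcs, each arc borders two polygons, and a polygon with $e$ sides is a union of $e-2$ triangles. So, up to a null set, $\R^3$ is the disjoint union of at most $36n^2$ cones
\[
\mathcal C=\{\xi=y_1\zeta_1+y_2\zeta_2+y_3\zeta_3;\ y_1,y_2,y_3>0\},
\]
where $(\zeta_1,\zeta_2,\zeta_3)$ is a basis and none of the $3n$ forms changes sign on $\mathcal C$.

Fix such a cone. If $l$ is one of the forms, the numbers $y_il(\zeta_i)$, $i=1,2,3$, are all nonnegative or all nonpositive. Hence $|y_il(\zeta_i)|\leq|l(\xi)|$. Applying this to the three rows of $G_j$, we get
\begin{equation}\label{key}
|y_iG_j\zeta_i|\leq|G_j\xi|\qquad(\xi\in\mathcal C,\ i=1,2,3,\ j=1,\dots,n).
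\end{equation}
For a nonempty set $I\subset\{1,2,3\}$, let $\partial_I=\prod_{i\in I}y_i\,\partial/\partial y_i$. Then $\partial_I[b_j(G_j\xi)]$ is the differential of order $|I|$ of $b_j$ at $G_j\xi$, applied to the vectors $y_iG_j\zeta_i$, $i\in I$. This differential has norm at most $C\|b_j\|_{C^3}|G_j\xi|^{-|I|}$ by homogeneity. So \eqref{key} gives
\[
\bigl|\partial_I[b_j(G_j\xi)]\bigr|\leq C\|b_j\|_{C^3}.
\]
In Leibniz's formula for $\partial_Ib$, each term contains at most three differentiated factors, and the other factors are orthogonal matrices. Therefore $|b|+|\partial_Ib|\leq CZ^3$ on $\mathcal C$.

The Marcinkiewicz theorem \cite[Section 6.2]{Grafakos} states that a function on $\R^3$, smooth in each open octant and bounded there together with all its derivatives $\partial_I$, is an $L^p$ multiplier, with norm at most $C_p$ times this bound. We apply it to $b\,\mathbf 1_{\mathcal C}$ in the variables $y$. Multiplier norms are invariant under linear changes of variables, so $b\,\mathbf 1_{\mathcal C}$ has norm at most $C_pZ^3$. Summing over the cones completes the proof.
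\end{proof}

To pass to symbols depending on $x$, we use a standard localization, proved in the Appendix.

\begin{lemma}\label{lemLoc}
For a smooth symbol $a$ and $1<p<\infty$,
\[
\|\Op(a)g\|_p\leq C_p\Bigl(1+\sup_{y\in\T^3}\|\Op(a(y,\cdot))\|_{L^p\to L^p}\Bigr)\|g\|_p+C'\|g\|_{-1,p}.
\]
Here $C_p$ depends only on $p$, while $C'$ depends on $p$ and on a bound for $\|a\|_{C^m}$, for a sufficiently large $m$.
\end{lemma}

\begin{proposition}\label{propLY}
There is a constant $C_1$, and for each integer $n\geq1$ a constant $C(n)$, such that
\begin{equation}\label{LY}
[v_n]_{p,q}\leq C_1n^5\|v_0\|_p+C(n)\|v_0\|_2\qquad(v_0\in\V).
\end{equation}
\end{proposition}

\begin{proof}
Let $a^{(j)}$ be the copy of $a_1$ built from the increments of $W$ on $[j-1,j]$. By the flow property,
\[
a_n(y,\xi)=a^{(n)}\bigl(X_{n-1}(y),G_n\xi\bigr)\cdots a^{(1)}\bigl(X_0(y),G_1\xi\bigr),\qquad G_j=DX_{j-1}(y)^{-T}.
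\]
Lemma \ref{lemMult} gives
\[
\sup_y\|\Op(a_n(y,\cdot))\|_{L^p\to L^p}\leq\Xi_n:=Cn^2\Bigl(1+\sum_{j=1}^n\|a^{(j)}\|_{C^3(\SS)}\Bigr)^3 .
\]
By \eqref{moments} and Minkowski's inequality, $\|\Xi_n\|_{L^q(\Omega)}\leq Cn^5$.

Fix $m$ sufficiently large. Let $T_R$ be the first time at which $\|X_t\|_{C^m}+\|X_t^{-1}\|_{C^m}+\|a_t\|_{C^m}$ exceeds $R$. Put $z_t=V_t-\Op(a_t)v_0$. Then $z_0=0$, and by \eqref{SDE} and \eqref{symbSDE},
\[
dz_t=\sum_k\bigl(K_k^{X_t}z_t+r_k(t)\bigr)\,dW^k_t+\bigl((J-\Gamma)^{X_t}z_t+r_0(t)\bigr)\,dt,
\]
where
\[
\begin{aligned}
r_k(t)&=\bigl(K_k^{X_t}\Op(a_t)-\Op(\kappa_k(\hat X_t)\,a_t)\bigr)v_0,\\
r_0(t)&=\bigl((J-\Gamma)^{X_t}\Op(a_t)-\Op(\jmath(\hat X_t)\,a_t)\bigr)v_0 .
\end{aligned}
\]
The operator $\Gamma$ is smoothing. So by \eqref{calc} and \eqref{symb}, $\|r_k(t)\|_p\leq C(R)\|v_0\|_{-1,p}$ for $t<T_R$ and $0\leq k\leq N$. Applying \eqref{ito1} to the stopped process, and then Gronwall's lemma, we get
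\[
[z_{n\wedge T_R}]_{p,q}\leq C(n,R)\|v_0\|_{-1,p}.
\]
On the event $\{T_R>n\}$, Lemma \ref{lemLoc} gives
\[
\|v_n\|_p=\|V_n\|_p\leq\|z_n\|_p+C_p(1+\Xi_n)\|v_0\|_p+C(R)\|v_0\|_{-1,p}.
\]
On its complement, the Cauchy--Schwarz inequality and \eqref{crude}, with $2q$ in place of $q$, give
\[
[\mathbf 1_{\{T_R\leq n\}}v_n]_{p,q}\leq\mathbb P(T_R\leq n)^{1/(2q)}e^{Cn}\|v_0\|_p .
\]
By \eqref{moments}, we can choose $R=R(n)$ so that this is at most $\|v_0\|_p$. Altogether,
\[
[v_n]_{p,q}\leq Cn^5\|v_0\|_p+C'(n)\|v_0\|_{-1,p}.
\]
Finally, the embedding $L^p\subset W^{-1,p}$ is compact, so $\|v_0\|_{-1,p}\leq\eps\|v_0\|_p+C_\eps\|v_0\|_2$ for every $\eps>0$. Taking $\eps=1/C'(n)$ yields \eqref{LY}.
\end{proof}

We can now iterate, and add the viscosity.

\begin{theorem}\label{thLp}
Let $2\leq p<\infty$, $1\leq q<\infty$, $\Lambda\geq0$ and $\eps>0$. There is a constant $C$ such that, for all $\nu\in[0,1]$, $t\geq0$ and $v_0\in\V$,
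\begin{equation}\label{subexp}
[S(t,0)v_0]_{p,q}\leq Ce^{\eps t}\|v_0\|_p .
\end{equation}
\end{theorem}

\begin{proof}
We may assume $q\geq2p$. First let $\nu=0$. Choose $n$ such that $2\leq C_1n^5\leq e^{\eps n}$. Conditioning on $\mathcal F_{jn}$ and using \eqref{LY} and \eqref{crude}, we get
\[
[v_{(j+1)n}]_{p,q}\leq C_1n^5[v_{jn}]_{p,q}+C(n)\|v_0\|_2 .
\]
Hence $[v_{jn}]_{p,q}\leq(1+C(n))\,e^{\eps jn}\|v_0\|_p$. Intermediate times are covered by \eqref{crude}.

For $0<\nu\leq1$, add to the family $(\sigma_k)$ the three constant fields $\sqrt{2\nu}\,e_i$, driven by a Brownian motion $W'$ independent of $W$. Let $\tilde v$ solve \eqref{lin} with zero viscosity for the enlarged family. The new fields leave the $K_k$ and $J$ unchanged, and the bounds \eqref{moments} are uniform in $\nu\leq1$. So $\tilde v$ satisfies \eqref{subexp} with a constant independent of $\nu$. In It\^o form, the new fields contribute the drift $\nu\Delta\tilde v$ and stochastic integrals with respect to $W'$. These integrals have zero conditional expectation given $W$. Thus $\E(\tilde v_t\,|\,W)$ solves \eqref{lin} with viscosity $\nu$, and it equals $S(t,0)v_0$ by uniqueness. Jensen's inequality concludes the proof.
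\end{proof}

\section{Viscosity and decay of parallel translations}

From now on, the family $(\sigma_k)$ is non-degenerate. We denote by $\|\cdot\|_{HS}$ the Hilbert--Schmidt norm. An operator on $H$ is extended by zero on $H^\perp$, and then to complex fields.

\begin{lemma}\label{lemGap}
There are $\Lambda\geq1$ and $\gamma\in(0,1]$ such that every symmetric operator $\rho$ on $H$ with a smooth kernel satisfies
\begin{equation}\label{gap}
\sum_k\|[L_k,\rho]\|_{HS}^2+4\|\Gamma_\Lambda\rho\|_{HS}^2\geq2\gamma\|\rho\|_{HS}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Otherwise there are such operators $\rho_j$ with $\|\rho_j\|_{HS}=1$ and
\[
\sum_k\|[L_k,\rho_j]\|_{HS}+\|\Gamma_j\rho_j\|_{HS}\longrightarrow0 .
\]
We construct an invariant measure as a microlocal defect measure \cite{Gerard}. For a bounded operator $T$ on $L^2$, put $\<T\>_j=\tr(\rho_jT\rho_j)$. Then $|\<T\>_j|\leq\|T\|$ and $\<T^*T\>_j\geq0$. If $T$ is compact, then
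\[
|\<T\>_j|\leq\|T\rho_j\|_{HS}\leq\|T(I-\Gamma_j)\|+\|T\|\,\|\Gamma_j\rho_j\|_{HS}\longrightarrow0 .
\]
By a diagonal argument, we may assume that $\mu(\varphi)=\lim_j\<\Op(\varphi I)\>_j$ exists for every $\varphi\in C^\infty(\SS)$. We have $\mu(1)=1$. If $\varphi>0$, then $\Op(\varphi I)\equiv\Op(\sqrt\varphi I)^*\Op(\sqrt\varphi I)$, so that $\mu(\varphi)\geq0$. Hence $\mu$ is a probability measure on $\SS$.

Let $T=\Op(\varphi I)$. Its symbol commutes with $\kappa_k$, so \eqref{calc} gives $[L_k,T]\equiv\Op((\hat\sigma_k\varphi)I)$. On the other hand, the kernel of $\rho_j$ being smooth, cyclicity of the trace gives
\[
\<[L_k,T]\>_j=\tr\bigl([\rho_j,L_k]\,T\rho_j\bigr)-\tr\bigl(\rho_jT\,[L_k,\rho_j]\bigr).
\]
The right hand side is at most $2\|T\|\,\|[L_k,\rho_j]\|_{HS}$ in absolute value, and tends to $0$. Thus $\mu(\hat\sigma_k\varphi)=0$ for all $k$ and $\varphi$, which contradicts non-degeneracy.
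\end{proof}

We fix this $\Lambda$ for the rest of the paper, and take $\Gamma=\Gamma_\Lambda$ in \eqref{lin}.

\begin{proposition}\label{propL2}
For $0<\nu\leq1$ and $v_0\in\V$, the solution of \eqref{lin} satisfies
\[
\E\|v_t\|_2^2\leq C\nu^{-3/4}e^{-\gamma t}\|v_0\|_2^2 .
\]
\end{proposition}

\begin{proof}
Let $\rho_t=\E(v_t\otimes v_t)$ be the operator $h\mapsto\E(\<v_t,h\>v_t)$. It has a smooth kernel by Proposition \ref{propWP}. It\^o's formula gives
\[
\frac{d\rho}{dt}=\frac12\sum_k[L_k,[L_k,\rho]]+\nu(\Delta\rho+\rho\Delta)-(\Gamma\rho+\rho\Gamma).
\]
The operators $[L_k,\rho]$ are symmetric, and $\tr(\rho\Delta\rho)\leq0$. So by \eqref{gap},
\[
\frac d{dt}\|\rho\|_{HS}^2\leq-\sum_k\|[L_k,\rho]\|_{HS}^2-4\|\Gamma\rho\|_{HS}^2\leq-2\gamma\|\rho\|_{HS}^2 .
\]
Therefore $\|\rho_t\|_{HS}\leq e^{-\gamma t}\|v_0\|_2^2$. The projection $\Gamma'=\Gamma_{\nu^{-1/2}}$ has rank at most $C\nu^{-3/2}$, so that
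\[
\E\|\Gamma'v_t\|_2^2=\tr(\Gamma'\rho_t)\leq C\nu^{-3/4}e^{-\gamma t}\|v_0\|_2^2 .
\]
By the energy identity,
\[
\frac d{dt}\E\|v_t\|_2^2\leq-2\nu\,\E\|\nabla v_t\|_2^2\leq-2\,\E\|v_t\|_2^2+2\,\E\|\Gamma'v_t\|_2^2 .
\]
Since $\gamma\leq1$, integrating this inequality gives the result.
\end{proof}

The loss $\nu^{-3/4}$ is too large for the nonlinear problem. Theorem \ref{thLp} allows us to replace it by an arbitrarily small power of $\nu$.

\begin{theorem}\label{thDecay}
Let $2\leq p\leq q<\infty$ and $\eta>0$. There are $C,\gamma'>0$ such that, for all $\nu\in(0,1]$, $t\geq0$ and $v_0\in\V$,
\begin{equation}\label{decay}
[S(t,0)v_0]_{p,q}\leq C\nu^{-\eta}e^{-\gamma't}\|v_0\|_p .
\end{equation}
\end{theorem}

\begin{proof}
Choose $0<\vartheta<\min(2/q,\,8\eta/3)$, and define $2\leq p_1\leq q_1<\infty$ by
\[
\frac1p=\frac\vartheta2+\frac{1-\vartheta}{p_1},\qquad\frac1q=\frac\vartheta2+\frac{1-\vartheta}{q_1}.
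\]
The orthogonal projection $P_0$ onto $H$ is bounded on $L^{p_1}$. The linear map $S(t,0)P_0$ has norm at most $C\nu^{-3/8}e^{-\gamma t/2}$ from $L^2$ to $L^2(\Omega;L^2)$, by Proposition \ref{propL2}. It has norm at most $Ce^{\gamma\vartheta t/4}$ from $L^{p_1}$ to $L^{q_1}(\Omega;L^{p_1})$, by Theorem \ref{thLp}. The Riesz--Thorin theorem for mixed norms \cite{BP} yields \eqref{decay} with $\gamma'=\gamma\vartheta/4$.
\end{proof}

\section{Global smooth solutions}

Fix $3<p<\infty$ and $q\geq2p$. Let $u$ be the solution of the truncated equation \eqref{trunc}, with $0<\nu\leq1$. Put
\[
\beta=\frac12+\frac3{2p},\qquad \lambda=M\nu^{-\beta},\qquad d_0=\|u_0\|_p+\int_0^\infty\|g_t\|_p\,dt .
\]
Adding and subtracting $\Gamma u$, we see that $u$ is a solution $w$ of
\begin{equation}\label{forced}
dw=(\nu\Delta w-\Gamma w+\div F+h)\,dt-\sum_kL_kw\circ dW^k_t,
\end{equation}
where
\[
F=-\theta(\|u\|_p/M)\bigl(u\otimes u-\Delta^{-1}\div\,\div(u\otimes u)\,I\bigr),\qquad h=\Gamma u+g .
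\]
Define $r=p^2/(p-2)\in(p,3p)$ and $s>1$ by $1/s=1/p+1/r$. The Calder\'on--Zygmund and H\"older inequalities give
\begin{equation}\label{F}
\|F\|_s\leq CM\|u\|_r .
\end{equation}

The term $h$ is controlled by the energy. Neither the noise nor the nonlinearity contributes to the energy balance, so almost surely
\[
\|u_t\|_2\leq e(t):=e^{-\nu t}\|u_0\|_2+\int_0^te^{-\nu(t-t')}\|g_{t'}\|_2\,dt' .
\]
Hence $\|h_t\|_p\leq\phi(t):=Ce(t)+\|g_t\|_p$, which is deterministic. We have $\|e\|_{L^q(0,\infty)}\leq\nu^{-1/q}d_0$. So the numbers $\phi_n=\int_n^{n+1}\phi(t)\,dt$ satisfy
\begin{equation}\label{phi}
\Bigl(\sum_{n\geq0}\phi_n^q\Bigr)^{1/q}\leq C\nu^{-1/q}d_0 .
\end{equation}

We introduce the notation
\[
\mathcal D(w)=\int|w|^{p-2}|\nabla w|^2\,dx,\qquad
\mathcal N_n(w)=\Bigl(\sup_{n\leq t\leq n+1}\|w_t\|_p^p+\nu\int_n^{n+1}\mathcal D(w_t)\,dt\Bigr)^{1/p}.
\]
The next lemma is a version of the $L^p$ energy estimate of H.~Beir\~ao da Veiga \cite{BdV}.

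\begin{lemma}\label{lemStep}
Let $w$ be a solution of \eqref{forced} on $[n,n+1]$, with values in $\V$ and with finite moments as in Proposition \ref{propWP}. Then
\begin{equation}\label{step}
\|\mathcal N_n(w)\|_{L^q(\Omega)}\leq C\bigl([w_n]_{p,q}+\lambda\|\mathcal N_n(u)\|_{L^q(\Omega)}+\phi_n\bigr).
\end{equation}
\end{lemma}

\begin{proof}
We apply \eqref{itoY} to $Y_t=\|w_t\|_p^p$. The viscous term contributes at most $-p\nu\mathcal D(w)$. The terms $-\Gamma w$ and $h$ contribute at most $CY$ and $pY^{1-1/p}\phi$. Since $(p-2)/r+2/s=1$, integration by parts and \eqref{F} give
\[
\begin{aligned}
p\int|w|^{p-2}\<w,\div F\>\,dx&\leq\nu\mathcal D(w)+C\nu^{-1}\int|w|^{p-2}|F|^2\,dx\\
&\leq\nu\mathcal D(w)+C\nu^{-1}M^2\|w\|_r^{p-2}\|u\|_r^2 .
\end{aligned}
\]
Put $\mathcal E(w)=\|w\|_p^p+\nu\mathcal D(w)$. Sobolev's inequality for $|w|^{p/2}$ gives $\|w\|_{3p}^p\leq C\nu^{-1}\mathcal E(w)$. Therefore
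\[
\|w\|_r^p\leq\bigl(\|w\|_p^p\bigr)^{1-3/p}\bigl(\|w\|_{3p}^p\bigr)^{3/p}\leq C\nu^{-3/p}\mathcal E(w),
\]
and the same holds for $u$. As $M^2\nu^{-1-3/p}=\lambda^2$, Young's inequality yields
\[
C\nu^{-1}M^2\|w\|_r^{p-2}\|u\|_r^2\leq C\lambda^2\mathcal E(w)^{1-2/p}\mathcal E(u)^{2/p}\leq\mathcal E(w)+C\lambda^p\mathcal E(u).
\]
Since $p-2>1$, we obtain
\[
dY+\nu\mathcal D(w)\,dt\leq\bigl(CY+C\lambda^p\mathcal E(u)+pY^{1-1/p}\phi\bigr)\,dt+d\mathcal M_t,
\]
where $\mathcal M$ is a martingale with $\mathcal M_n=0$ and $d\<\mathcal M\>_t\leq CY_t^2\,dt$.

For $t\in[n,n+1]$, let $U_t=\sup_{[n,t]}Y+\nu\int_n^t\mathcal D(w)\,dt'$. We have
\[
p\int_n^tY^{1-1/p}\phi\,dt'\leq\frac14U_t+C\phi_n^p,\qquad \int_n^{n+1}\mathcal E(u)\,dt'\leq\mathcal N_n(u)^p .
\]
It follows that
\[
U_t\leq C\Bigl(Y_n+\lambda^p\mathcal N_n(u)^p+\phi_n^p+\int_n^tY\,dt'+\sup_{[n,t]}|\mathcal M|\Bigr).
\]
We raise this to the power $q/p\geq2$ and take expectations. By the Burkholder--Davis--Gundy inequality, the last two terms contribute at most $C\int_n^t\E\,U_{t'}^{q/p}\,dt'$. Gronwall's lemma gives \eqref{step}.
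\end{proof}

\begin{proposition}\label{propGlobal}
For every $\eta>0$ there are $c,C>0$ such that, if $\lambda\leq c\nu^\eta$, then
\begin{equation}\label{global}
\Bigl(\E\sup_{t\geq0}\|u_t\|_p^q\Bigr)^{1/q}\leq C\nu^{-\eta-1/q}d_0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $x_n=[u_n]_{p,q}$. All the moments below are finite by Proposition \ref{propWP}. If $c$ is small, Lemma \ref{lemStep} with $w=u$ gives
\begin{equation}\label{Nu}
\|\mathcal N_n(u)\|_{L^q(\Omega)}\leq C(x_n+\phi_n).
\end{equation}
The process $w_t=u_t-S(t,n)u_n$ also solves \eqref{forced} on $[n,n+1]$, with $w_n=0$. Denote by $\zeta_{n+1}$ its value at time $n+1$. It is $\mathcal F_{n+1}$-measurable, and by \eqref{step} and \eqref{Nu},
\[
[\zeta_{n+1}]_{p,q}\leq C(\lambda x_n+\phi_n).
\]
By linearity of \eqref{lin},
\[
u_n=S(n,0)u_0+\sum_{j=1}^nS(n,j)\zeta_j .
\]
We apply Theorem \ref{thDecay} to each term, conditionally on $\mathcal F_j$:
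\[
x_n\leq C\nu^{-\eta}\Bigl(e^{-\gamma'n}\|u_0\|_p+\sum_{j=1}^ne^{-\gamma'(n-j)}(\lambda x_{j-1}+\phi_{j-1})\Bigr).
\]
Let $\Sigma_m=(\sum_{n=0}^mx_n^q)^{1/q}$. Young's inequality for convolutions and \eqref{phi} give
\[
\Sigma_m\leq C\nu^{-\eta}\bigl(\nu^{-1/q}d_0+\lambda\Sigma_m\bigr),
\]
with $C$ independent of $m$. If $c$ is small, the last term is absorbed, so $\Sigma_m\leq C\nu^{-\eta-1/q}d_0$ for all $m$. Finally,
\[
\E\sup_{t\geq0}\|u_t\|_p^q\leq\sum_{n\geq0}\E\,\mathcal N_n(u)^q,
\]
and \eqref{global} follows from \eqref{Nu} and \eqref{phi}.
\end{proof}

It remains to remove the truncation and to return to the original variables.

\begin{theorem}\label{thmain}
Let $(\sigma_1,\dots,\sigma_N)$ be a non-degenerate family of smooth divergence free fields on $\T^3$. Let $3<p<\infty$, $\delta>0$ and $R>0$. There is $A_0$, depending only on this family and on $p,\delta,R$, with the following property. If $A\geq A_0$, and if $u_0\in\V$ and $f\in C([0,\infty);\V)$ satisfy
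\[
\|u_0\|_p+\int_0^\infty\|f_t\|_p\,dt\leq A^{\frac12-\frac3{2p}-\delta},
\]
then, with probability at least $1-A^{-R}$, the smooth solution of \eqref{NS} exists for all $t\geq0$ and satisfies
\[
\sup_{t\geq0}\|u_t\|_p\leq A^{\frac12-\frac3{2p}-\frac\delta2}.
\]
\end{theorem}

\begin{proof}
In the variables of \eqref{NSnu}, the hypothesis reads $d_0\leq\nu^{\beta+\delta}$. Take
\[
M=\nu^{\beta+\delta/2},\qquad\eta=\delta/8,\qquad q\geq2p\ \text{ such that }\ 3\delta q/8>R+1 .
\]
Then $\lambda=\nu^{\delta/2}\leq c\nu^\eta$ for small $\nu$. By \eqref{global} and Markov's inequality, the solution of \eqref{trunc} satisfies
\[
\mathbb P\Bigl(\sup_{t\geq0}\|u_t\|_p\geq M\Bigr)\leq C\bigl(\nu^{-\delta/8-1/q}\,\nu^{\delta/2}\bigr)^q=C\nu^{3\delta q/8-1}\leq\nu^R
\]
for small $\nu$. Outside this event the truncation never acts, so $u$ is a global smooth solution of \eqref{NSnu} with $\|u_t\|_p<M$. In the original variables this bound becomes $M/\nu=A^{\frac12-\frac3{2p}-\frac\delta2}$.
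\end{proof}

\begin{remark}\rm
For $\gamma>1/2$, the space $H^\gamma$ embeds in some $L^p$ with $p>3$. So for smooth mean zero data in a ball of $H^\gamma$, the conclusion of \cite{Agresti2} holds with every non-degenerate noise, and the required intensity is polynomial in the radius of the ball. Taking $p$ large shows that bounded data of size $A^{1/2-\delta}$ are allowed. Equivalently, for a noise of order one and a small viscosity $\nu$, the classical smallness condition $\|u_0\|_\infty\leq c\nu$ is replaced by $\|u_0\|_\infty\leq\nu^{1/2+\delta}$.
\end{remark}

\begin{remark}\rm
We do not prove that the exponent is optimal, but it is the one suggested by scaling. A datum of norm $d$ in $L^p$, concentrated at a length $l$, has Reynolds number $d\,l^{1-3/p}$. If $l\ll A^{-1/2}$, then during the viscous time $l^2$ a smooth noise acts on it almost as a rigid translation. Once $d\gg A^{\frac12-\frac3{2p}}$, there are thus data of large Reynolds number which should evolve as in the deterministic equations.
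\end{remark}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lemLoc}]
Expand $a(x,\xi)=\sum_{\ell\in\Z^3}e^{i\ell\cdot x}a_\ell(\xi)$. By Mikhlin's theorem,
\[
\Theta=\sum_\ell|\ell|\,\|\Op(a_\ell)\|_{L^p\to L^p}
\]
is bounded in terms of $\|a\|_{C^m}$. Divide $\T^3$ into congruent cubes $Q_i$, with centres $y_i$ and diameter at most $1/(1+\Theta)$. Let $0\leq\chi_i\leq1$ be smooth, equal to $1$ on $Q_i$ and supported in the concentric cube of double side. On $Q_i$ we have
\[
\Op(a)g=\Op(a)(\chi_ig)+[\chi_i,\Op(a)]g .
\]
The commutator has order $-1$, so the last term has $L^p$ norm at most $C'\|g\|_{-1,p}$. Also, on $Q_i$,
\[
\bigl|\Op(a)(\chi_ig)-\Op(a(y_i,\cdot))(\chi_ig)\bigr|\leq\mathrm{diam}(Q_i)\sum_\ell|\ell|\,|\Op(a_\ell)(\chi_ig)| .
\]
It follows that
\[
\|\Op(a)g\|_{L^p(Q_i)}\leq\bigl(1+\|\Op(a(y_i,\cdot))\|_{L^p\to L^p}\bigr)\|\chi_ig\|_p+C'\|g\|_{-1,p}.
\]
Each point lies in the support of at most $27$ functions $\chi_i$, and the number of cubes is bounded in terms of $\Theta$. Summing the $p$-th powers gives the lemma.
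\end{proof}

\begin{proof}[Proof of Proposition \ref{propH} (ii)]
Suppose that degenerate families converge in $C^1$. A weak limit point of their invariant measures is invariant for the limit family. This proves openness.

For a divergence free field $\tau$, let $j_x\tau=(\tau(x),D\tau(x))$. It belongs to the space $\mathcal J=\R^3\times\mathfrak{sl}_3(\R)$, of dimension $11$. Let $\mathfrak g$ be the Lie algebra generated by the $\sigma_k$, and consider the condition
\begin{equation}\label{bracket}
j_x\mathfrak g=\mathcal J\qquad\text{for every }x\in\T^3 .
\end{equation}

We first check that \eqref{bracket} implies non-degeneracy. Let $\mu$ be invariant. Then $\div(\mu\hat\tau)=0$ on $\SS$ for every $\tau\in\mathfrak g$. By \eqref{bracket} the fields $\hat\tau$ span every tangent space of $\SS$, so $\mu$ has a smooth density by elliptic regularity. Given $(x,\xi)\in\SS$, choose $\tau\in\mathfrak g$ with $\tau(x)=0$ and $D\tau(x)=3\xi\xi^T-I$. Then $\hat\tau$ vanishes at $(x,\xi)$, and its divergence there equals $6$. So the density vanishes at $(x,\xi)$. This holds at every point, which is absurd.

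We now show that \eqref{bracket} is dense, by the usual transversality argument. Only $\sigma_1$ and $\sigma_2$ will be perturbed. The image of $(\sigma_1,\sigma_2):\T^3\to\R^6$ is a null set. After adding small constant vectors, we may therefore assume that $\sigma_1,\sigma_2$ have no common zero. Then $\T^3$ is the union of two compact sets $E_1,E_2$ such that $\sigma_i\neq0$ on $E_i$. For $\tau$ smooth and divergence free, put
\[
\Psi_x(\tau)=\bigl(j_x(\mathrm{ad}_{\sigma_1}^{2i}\tau)\bigr)_{0\leq i\leq13}\in\mathcal J^{14}.
\]

We claim that $\Psi_x$ is onto for $x\in E_1$. Choose volume preserving coordinates $y$ centred at $x$ in which $\sigma_1=\partial_1$, so that $\mathrm{ad}_{\sigma_1}=\partial_1$. Let $(c_i,C_i)\in\mathcal J$ be given for $0\leq i\leq13$. There is a polynomial field $\tau^0$ with $\partial_1^{2i}\tau^0(0)=c_i$ and $D\partial_1^{2i}\tau^0(0)=C_i$ for all $i$, because these conditions involve distinct Taylor coefficients. The field
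\[
\tau(y)=\tau^0(y)-e_2\int_0^{y_2}\div\,\tau^0(y_1,t,y_3)\,dt
\]
is divergence free. It satisfies the same conditions, since $\partial_1^{2i}\div\,\tau^0(0)=\tr\,C_i=0$. Writing it as a curl near $x$ and cutting off the potential, we get a divergence free field on $\T^3$ which agrees with $\tau$ near $x$. This proves the claim.

By compactness, there is a finite dimensional space $\mathcal W$ of smooth divergence free fields on which $\Psi_x$ is onto for every $x$ in a neighbourhood $O$ of $E_1$. The map $(x,\tau)\mapsto\Psi_x(\sigma_2+\tau)$ is then a submersion on $O\times\mathcal W$. The $14$-tuples which do not span $\mathcal J$ form a finite union of submanifolds of codimension at least $4$. Their preimage has dimension less than $\dim\mathcal W$, so its projection to $\mathcal W$ is a null set. Hence there are arbitrarily small $\tau\in\mathcal W$ such that $\Psi_x(\sigma_2+\tau)$ spans $\mathcal J$ for all $x\in E_1$. This property is stable under small perturbations in $C^\infty$. We may therefore exchange the roles of the two fields and repeat the argument on $E_2$. The resulting family satisfies \eqref{bracket}.
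\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Agresti1} A. Agresti, Global smooth solutions by transport noise of 3D Navier--Stokes equations with small hyperviscosity, arXiv:2406.09267, to appear in Ann. Probab.

\bibitem{Agresti2} A. Agresti, On the absence of blow-up in the 3D Navier--Stokes equations with transport noise, arXiv:2607.15140.

\bibitem{ABL} A. Agresti, F. Butori, E. Luongo, Global smooth solutions by high mode Lie-transport noise for logarithmically hyperdissipative Navier--Stokes equations, arXiv:2606.28575.

\bibitem{AG} L. Ambrosio, N. Gigli, Construction of the parallel transport in the Wasserstein space, Methods Appl. Anal. 15 (2008).

\bibitem{BBP} J. Bedrossian, A. Blumenthal, S. Punshon-Smith, Almost-sure enhanced dissipation and uniform-in-diffusivity exponential mixing for advection-diffusion by stochastic Navier--Stokes, Probab. Theory Related Fields 179 (2021).

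\bibitem{BFP} J. Bedrossian, P. Flynn, S. Punshon-Smith, Negative regularity mixing for random volume preserving diffeomorphisms, preprint, 2024.

\bibitem{BdV} H. Beir\~ao da Veiga, Existence and asymptotic behavior for strong solutions of the Navier--Stokes equations in the whole space, Indiana Univ. Math. J. 36 (1987).

\bibitem{BP} A. Benedek, R. Panzone, The spaces $L^p$, with mixed norm, Duke Math. J. 28 (1961).

\bibitem{CI} P. Constantin, G. Iyer, A stochastic Lagrangian representation of the three-dimensional incompressible Navier--Stokes equations, Comm. Pure Appl. Math. 61 (2008).

\bibitem{CKRZ} P. Constantin, A. Kiselev, L. Ryzhik, A. Zlato\v s, Diffusion and mixing in fluid flow, Ann. of Math. 168 (2008).

\bibitem{CM} A. B. Cruzeiro, P. Malliavin, Nonergodicity of Euler fluid dynamics on tori versus positivity of the Arnold--Ricci tensor, J. Funct. Anal. 254 (2008).

\bibitem{DD} J. DeWitt, D. Dolgopyat, Conservative coexpanding on average diffeomorphisms, preprint, 2025.

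\bibitem{DFL} H. Ding, S. Fang, X.-D. Li, Stochastic differential equations and stochastic parallel translations in the Wasserstein space, arXiv preprint, 2023.

\bibitem{DKK} D. Dolgopyat, V. Kaloshin, L. Koralov, Sample path properties of the stochastic flows, Ann. Probab. 32 (2004).

\bibitem{FGP} F. Flandoli, M. Gubinelli, E. Priola, Well-posedness of the transport equation by stochastic perturbation, Invent. Math. 180 (2010).

\bibitem{FL} F. Flandoli, D. Luo, High mode transport noise improves vorticity blow-up control in 3D Navier--Stokes equations, Probab. Theory Related Fields 180 (2021).

\bibitem{FP} C. Foias, G. Prodi, Sur le comportement global des solutions non-stationnaires des \'equations de Navier--Stokes en dimension 2, Rend. Sem. Mat. Univ. Padova 39 (1967).

\bibitem{Furstenberg} H. Furstenberg, Noncommuting random products, Trans. Amer. Math. Soc. 108 (1963).

\bibitem{Galeati} L. Galeati, On the convergence of stochastic transport equations to a deterministic parabolic one, Stoch. Partial Differ. Equ. Anal. Comput. 8 (2020).

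\bibitem{Gerard} P. G\'erard, Microlocal defect measures, Comm. Partial Differential Equations 16 (1991).

\bibitem{GY} B. Gess, I. Yaroslavtsev, Stabilization by transport noise and enhanced dissipation in the Kraichnan model, J. Evol. Equ. 25 (2025).

\bibitem{Grafakos} L. Grafakos, Classical Fourier Analysis, third edition, Springer, 2014.

\bibitem{Hormander} L. H\"ormander, The Analysis of Linear Partial Differential Operators III, Springer, 1985.

\bibitem{IXZ} G. Iyer, X. Xu, A. Zlato\v s, Convection-induced singularity suppression in the Keller--Segel and other non-linear PDEs, Trans. Amer. Math. Soc. 374 (2021).

\bibitem{JR} S. Jiao, M. Romito, Delayed blow-up in 3D fluids via pseudo-transport noise, arXiv:2605.28194.

\bibitem{KX} A. Kiselev, X. Xu, Suppression of chemotactic explosion by mixing, Arch. Ration. Mech. Anal. 222 (2016).

\bibitem{KW} A. Kumar, F. Weber, Mixing and small-scale formation in a passive divergence-free vector field, arXiv:2605.12883.

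\bibitem{Kunita} H. Kunita, Stochastic Flows and Stochastic Differential Equations, Cambridge University Press, 1990.

\bibitem{LY} A. Lasota, J. A. Yorke, On the existence of invariant measures for piecewise monotonic transformations, Trans. Amer. Math. Soc. 186 (1973).

\bibitem{LeiRen} Z. Lei, X. Ren, A simplified proof of finite-time blowup of Navier--Stokes with smooth forcing, arXiv:2611.41379.

\bibitem{LiuRockner} W. Liu, M. R\"ockner, Stochastic Partial Differential Equations: An Introduction, Springer, 2015.

\bibitem{Lott} J. Lott, Some geometric calculations on Wasserstein space, Comm. Math. Phys. 277 (2008).

\bibitem{LTZ} D. Luo, B. Tang, G. Zhao, An elementary approach to mixing and dissipation enhancement by transport noise, arXiv:2402.07484.

\bibitem{Martin} A. Martin, Stochastic parallel transport on the Wasserstein space and equivariant diffusions on the group of diffeomorphisms over a closed Riemannian manifold, preprint.

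\bibitem{MR} R. Mikulevicius, B. L. Rozovskii, Stochastic Navier--Stokes equations for turbulent flows, SIAM J. Math. Anal. 35 (2004).

\bibitem{Taylor} M. E. Taylor, Pseudodifferential Operators, Princeton University Press, 1981.

\bibitem{Vishik} M. Vishik, Spectrum of small oscillations of an ideal fluid and Lyapunov exponents, J. Math. Pures Appl. 75 (1996).

\bibitem{Zhao} M. Zhao, Delayed blow-up by transport noise for the 3D Navier--Stokes equation with Navier-slip boundary conditions, arXiv:2606.19060.

\end{thebibliography}

\end{document}
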